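# Murphy's law for tangent cones of Schubert varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the multiplicity of a Schubert variety in $GL_n/B$ depends on the characteristic of the ground field: for every prime $p$ there is an example with $n=O((\log p)^3)$. We also disprove the conjectures of Li and Yong that tangent cones of these varieties are Cohen–Macaulay and have reduced Gröbner degenerations. Both results follow from a universality theorem. Up to smooth morphisms and a nilpotent thickening, the normal cone of every closed subscheme of $\mathbb A^r_{\mathbb Z}$ occurs in the tangent cone of a Schubert variety.

## 1. Introduction

### Known results

Let $X_w\subset G/B$ be a Schubert variety and let $v\le w$ be a torus-fixed point. Kumar [Ku] computed the torus character of the coordinate ring $\operatorname{gr}\mathcal O_{X_w,v}$ of the tangent cone and deduced a smoothness criterion. Neither answer depends on the characteristic. In [Ku, §4] he also studied the graded algebra structure of this ring, which governs the Hilbert–Samuel multiplicity and is much less well understood.

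Multiplicity formulas are known for minuscule flag varieties [LW], for covexillary permutations [LY2] and their analogues in classical types [AIJK], and at cominuscule points [GK]. For general Schubert varieties in $GL_n/B$, the following questions have, to my knowledge, remained open.

1. Is the multiplicity independent of the characteristic? See [LY2, §1.1].
2. Is the tangent cone Cohen–Macaulay? This was conjectured by Li and Yong [LY1]; see also [WY, Conjecture 7.48].
3. Is the tangent cone reduced? Li and Yong conjectured more: that it has a reduced equidimensional Gröbner degeneration, even one given by a shellable ball or sphere [LY2, §§1.1, 8].

All three answers are positive for covexillary $w$ [LY2]. Kumar's criterion for a tangent cone to be non-reduced [Ku, Proposition 4.9] never applies in type A, by the description of tangent spaces in [LS].

### New results

We answer all three questions negatively, already at the identity point $\mathrm{id}$. Write $\operatorname{mult}_p(w)$ for the multiplicity of $X_w$ at $\mathrm{id}$ in characteristic $p\ge 0$.

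**Theorem A.** There is an absolute constant $C$ with the following property. For every integer $M\ge2$ there are $n\le C(\log M)^3$ and $w\in S_n$ such that
$$\operatorname{mult}_p(w)>\operatorname{mult}_0(w)\qquad\text{for every prime } p\mid M .$$

Thus no formula depending only on $v$ and $w$ gives the multiplicity over all fields. Moreover, for large $n$, the largest exceptional prime for $GL_n$ is at least $\exp(cn^{1/3})$, for a constant $c>0$.

**Theorem B.** There is a permutation $w$ such that, over every algebraically closed field, the tangent cone of $X_w$ at $\mathrm{id}$ has the following properties.

1. It has an embedded component, so it is not Cohen–Macaulay.
2. It is non-reduced at the generic point of some irreducible component.
3. Its underlying reduced scheme is not Cohen–Macaulay.

Both theorems come from a form of Murphy's law, in the spirit of Vakil [V]. Throughout, the base ring $\Bbbk$ is $\mathbb Z$ or an algebraically closed field. Over $\mathbb Z$, a Schubert variety means the closure of the one over $\mathbb Q$.

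For an ideal sheaf $I$ on a scheme $S$, let
$$D(S,I)=\operatorname{Spec}_S\mathcal O_S[t,\,I/t]$$
be the deformation to the normal cone. Its fibre $\{t=0\}$ is the normal cone of $V(I)$. If $I$ is the ideal of a $\Bbbk$-point $x$, we write $D(S,x)$; over a field, its fibre $\{t=0\}$ is the tangent cone at $x$.

Let $D'$ and $D$ be two such spaces, with parameters $s$ and $t$. Write $D'\prec_N D$ if there are smooth morphisms $D'\leftarrow U\to D$ such that the image of $U$ in $D'$ contains $\{s=0\}$ and
$$t=(\text{unit})\cdot s^N\quad\text{on }U .$$

**Theorem C.** For every ideal $\mathfrak a\subset\mathbb Z[z_1,\dots,z_r]$ there are an integer $N\ge2$ and a permutation $w$, both independent of $\Bbbk$, such that
$$D(\mathbb A^r,\mathfrak a)\prec_N D(X_w,\mathrm{id}).$$

For example, the normal cone of a local complete intersection is a vector bundle over it. So every reduced local complete intersection singularity defined over $\mathbb Z$ occurs, up to smooth equivalence, on a reduced tangent cone. We also obtain the following.

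**Corollary D.** Every singularity of every blow-up of $\mathbb A^r_{\mathbb Z}$ occurs, up to smooth equivalence, on the blow-up of some Schubert variety along $\mathrm{id}$.

### Method

We prove Theorem C by five explicit reductions, in §§3–7. Section 3 is the von Staudt construction behind Mnëv's universality theorem; see [LV]. Section 6 is a bigraded version of the passage from ADHM data to transversal slices, due to Nakajima, Maffei and Mirković–Vybornov [Ma, MV]. We prove the version needed here directly.

The main new steps are in §§4 and 5. They encode an arbitrary incidence configuration in the normal cone of a scheme of commuting matrices.

## 2. Deformation spaces

We use the following elementary facts.

**(D1)** If $D''\prec_{N'}D'\prec_N D$, then $D''\prec_{NN'}D$. To see this, take the fibre product of the two correspondences over $D'$.

**(D2)** If $S'\to S$ is smooth, then $D(S',I\mathcal O_{S'})=D(S,I)\times_SS'$, by flatness.

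**(D3)** If $u_1,\dots,u_k$ are the coordinates on $\mathbb A^k$, then $D(S\times\mathbb A^k,\,I+(u))=D(S,I)\times\mathbb A^k$. The new coordinates are $u_i/t$.

**(D4)** If $X\subset\mathbb A^k$ is an integral closed subscheme containing the origin, then $D(X,0)$ is the closure of $\{(t,u):t\ne0,\ tu\in X\}$.

The next lemma expresses the familiar fact that the normal cone is intrinsic [BF].

**Lemma 2.1.** Let $S$ be an open subscheme of an affine space, with an ideal $I$. Suppose that an open subscheme of $V(I)$ has a smooth surjection onto $Y=V(\mathfrak a)\subset\mathbb A^r$. Then $D(\mathbb A^r,\mathfrak a)\prec_1D(S,I)$.

*Proof.* We work locally on that open subscheme and take a disjoint union at the end. So we may assume that $S$ is affine and that the smooth map $V(I)\to Y$ lifts to $f:S\to\mathbb A^r$.

The map $F:S\times\mathbb A^r\to\mathbb A^r$, $F(x,u)=f(x)+u$, is smooth. The inclusion $V(I)\times0\subset F^{-1}(Y)$ is a closed immersion of smooth $Y$-schemes. Locally it is therefore cut out by functions $h_1,\dots,h_k$ with independent relative differentials.

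Lift the $h_i$ to $S\times\mathbb A^r$. Near the point considered, $(F,h)$ is a smooth map to $\mathbb A^r\times\mathbb A^k$, and the preimage of $Y\times0$ is $V(I)\times0$. Now apply (D2) and (D3). ∎

## 3. From arbitrary ideals to incidence ideals

Fix $E\subset\{1,\dots,q\}\times\{1,\dots,N\}$. Let $S_E$ be the space of nonzero column vectors $x_1,\dots,x_q\in\mathbb A^3$ and arbitrary row vectors $\ell_1,\dots,\ell_N\in\mathbb A^3$. Put
$$\mathfrak b_E=(\ell_kx_i:(i,k)\in E).$$

**Proposition 3.1.** For every $\mathfrak a$ there is such a set $E$, with $N\ge2$, for which $D(\mathbb A^r,\mathfrak a)\prec_1D(S_E,\mathfrak b_E)$. For $r=0$ and $\mathfrak a=(M)$ one can take $q,N=O(\log M)$.

*Proof.* We specify points and lines of $\mathbb P^2$ with prescribed incidences. Begin with a frame consisting of the affine points $(0,0)$ and $(1,1)$ and the points at infinity of the two axes.

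We may adjoin the line through two points, or the common point of two lines, provided the two are distinct in every fibre. Over any ring, the two new incidence equations then have a unique solution. Each step below has this form, except the introduction of the variables and of the final equations.

Adjoin the diagonal, the line at infinity, and their common point. For each variable $z_j$, introduce a free point of the diagonal. On the open set where it is finite, write it as $(z_j,z_j)$.

Suppose $(a,a)$ and $(b,b)$ have been constructed. Vertical and horizontal lines give the line $x=a$ and the points $(0,b)$ and $(1,b)$. Then:

- the parallel to the diagonal through $(0,b)$ meets $x=a$ at $(a,a+b)$;
- the line through $(0,0)$ and $(1,b)$ meets $x=a$ at $(a,ab)$.

Horizontal projection to the diagonal gives $(a+b,a+b)$ and $(ab,ab)$.

Write each of finitely many generators of $\mathfrak a$ as $f-g$, where $f$ and $g$ have nonnegative integer coefficients. Construct $(f,f)$ and the line $y=g$, and require them to be incident.

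With the frame fixed and the variable points finite, the resulting incidence scheme is $Y=V(\mathfrak a)$. Allowing the frame to be any four points in general position gives $PGL_3\times Y$. Choosing nonzero vectors to represent the points and lines gives a torus torsor over $PGL_3\times Y$. This torsor is open in $V(\mathfrak b_E)$, so Lemma 2.1 applies.

Finally, $M$ is obtained from $1$ by $O(\log M)$ additions. ∎

## 4. From incidence ideals to chain ideals

Fix positive integers $m,L,d_0,\dots,d_L$. Let $T$ be the affine space of tuples consisting of

- diagonal $m\times m$ matrices $A_1,\dots,A_L$,
- a $d_0\times m$ matrix $P$,
- $d_j\times d_0$ matrices $\Phi_j$, for $1\le j\le L$.

The *chain ideal* $I\subset\Bbbk[T]$ is generated by the entries of
$$\Phi_j\,P\,A_1A_2\cdots A_j\qquad(1\le j\le L).$$

**Proposition 4.1.** For every $E$ as in §3 there is a chain ideal, with $m=q+8$, $L=3N$ and all $d_j\le4$, such that $D(S_E,\mathfrak b_E)\prec_ND(T,I)$.

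*Proof.* Take $d_0=4$ and $(d_{3k-2},d_{3k-1},d_{3k})=(1,1,4)$ for $1\le k\le N$. Write $P=(Q\mid P')$, with $Q$ of size $4\times4$. Call the columns of $Q$ *reference columns* and those of $P'$ *marked columns*.

Consider the open set where the first three marked columns and the fourth standard basis vector form an invertible matrix $h$. The substitution $P\mapsto h^{-1}P$, $\Phi_j\mapsto\Phi_jh$ preserves the generators of $I$. It identifies this open set with the product of an open subset of $\mathbb A^{12}$ and the affine subspace $T'\subset T$ on which
$$P'=\begin{pmatrix}1_3&x_0&x_1&\cdots&x_q\\0&s&y_1&\cdots&y_q\end{pmatrix}.$$
Here the $x_i$ are column vectors of length three. By (D2), we may replace $T$ by $T'$. Let $c_i$ be the column containing $x_i$.

The coordinate ring $R$ of $D(T',I)$ is generated over $\Bbbk[T'][t]$ by the entries of
$$Z_j=t^{-1}\Phi_jPA_1\cdots A_j .$$
We shall compute one localization of $R$.

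**A change of variables.** For each column of $P$ and each $k$, consider the corresponding diagonal entries of $A_{3k-2},A_{3k-1},A_{3k}$. Declare exactly one of the three *active*:

- the first, for a reference column;
- the third, for a column $c_i$ with $(i,k)\in E$;
- the second, for every other marked column.

Write each active entry as $s\varepsilon$ and each inactive entry as $\varepsilon$, using a separate new variable $\varepsilon$ for each entry. Introduce further new variables by
$$t=s^N\theta,\qquad y_i=sy_i',$$
$$\Phi_{3k-2}=s^{N-k}\psi_k,\qquad \Phi_{3k-1}=s^{N-k}\varphi_k,\qquad\Phi_{3k}=s^{N-k}\Gamma_k,$$
where
$$\psi_k=(s\psi_{k1},\,s\psi_{k2},\,s\psi_{k3},\,\psi_{k4}),\qquad\varphi_k=(\ell_k,\lambda_k).$$
Keep the variables $s$, $Q$ and $x_i$. We have only rescaled variables by powers of $s$, so the new variables are algebraically independent.

Up to a factor $\theta^{-1}$ times a product of $\varepsilon$'s, the column of $Z_j$ corresponding to a column $c$ of $P$ is as follows.

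| | reference $c$ | $c=c_i$ with $(i,k)\in E$ | other marked $c$ |
|---|---|---|---|
| $Z_{3k-2}$ | $\psi_kc$ | $\psi_kc/s$ | $\psi_kc/s$ |
| $Z_{3k-1}$ | $\varphi_kc$ | $\varphi_kc/s$ | $\varphi_kc$ |
| $Z_{3k}$ | $\Gamma_kc$ | $\Gamma_kc$ | $\Gamma_kc$ |

Define $R'$ by starting from the polynomial ring in the new variables, adjoining the fractions $\ell_kx_i/s$ for $(i,k)\in E$, and inverting
$$\text{all }\varepsilon,\quad\theta,\quad\psi_{k4},\quad\det\Gamma_k,\quad\det Q,\quad\text{all entries of }Q^{-1}P'.\tag{4.1}$$
The last entry of every marked column is divisible by $s$. Hence the table shows that $R\subset R'$.

**The ring $R'$ is a localization of $R$.** Let $R^\sharp\subset R'$ be obtained from $R$ by inverting all its elements that are units of $R'$. Then an element of $R^\sharp$ that is a unit of $R'$ is already a unit of $R^\sharp$. We use this repeatedly to show that $R^\sharp=R'$. To begin with, $\det Q$, the entries of $Q^{-1}P'$, and the inactive entries are units of $R^\sharp$.

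*Step 1.* Let $\sigma_{c,k}$ be the diagonal entry of $A_1\cdots A_{3k}$ belonging to the column $c$. Let $Z^Q_{3k}$ be the submatrix of $Z_{3k}$ in the reference columns. It is invertible over $R'$, hence over $R^\sharp$.

For a reference column $\rho$ and a marked column $c$, the $(\rho,c)$ entry of $(Z^Q_{3k})^{-1}Z_{3k}$ is
$$(Q^{-1}P)_{\rho c}\;\sigma_{c,k}/\sigma_{\rho,k}.$$
So $\sigma_{c,k}/\sigma_{\rho,k}$ lies in $R^\sharp$, and it is a unit. Comparing $k$ with $k-1$, we see that all active entries of $A_{3k-2},A_{3k-1},A_{3k}$ agree up to units of $R^\sharp$. Let $s_k$ be one of them.

*Step 2.* Put $\widehat\psi_k=s_1\cdots s_k\,\Phi_{3k-2}/t$. The reference columns of $Z_{3k-2}$ show that $\widehat\psi_k$ has entries in $R^\sharp$. The marked columns show that
$$\widehat\psi_kc\in s_kR^\sharp\quad\text{for every marked }c.$$
Applying this to the first three marked columns and to $c_0$ gives $(\widehat\psi_k)_4\,s\in s_kR^\sharp$. Since $(\widehat\psi_k)_4$ is a unit of $R'$, we get $s/s_k\in R^\sharp$. This ratio is again a unit. Hence every $\varepsilon$ is a unit of $R^\sharp$.

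*Step 3.* The matrix $\Gamma_N=\Phi_{3N}$ has entries in $R$ and is invertible over $R^\sharp$. By the table, $\theta^{-1}\Gamma_N$ has entries in $R^\sharp$. So $\theta$ is a unit of $R^\sharp$.

The reference columns now show that all $\Gamma_k,\varphi_k,\psi_k$ have entries in $R^\sharp$. The first three marked columns give $\psi_{k1},\psi_{k2},\psi_{k3}\in R^\sharp$. Finally, for $1\le i\le q$,
$$\psi_kc_i/s=(\psi_{k1},\psi_{k2},\psi_{k3})\,x_i+\psi_{k4}y_i',\qquad\varphi_kc_i/s=\ell_kx_i/s+\lambda_ky_i'.$$
The first identity gives $y_i'\in R^\sharp$. The second gives $\ell_kx_i/s\in R^\sharp$ for $(i,k)\in E$. Thus $R^\sharp=R'$.

**Conclusion.** Since $R'$ is finitely generated, $\operatorname{Spec}R'$ is open in $D(T',I)$. By the definition of $R'$, the part of $\operatorname{Spec}R'$ where $x_1,\dots,x_q\neq0$ is also open in the product of $D(S_E,\mathfrak b_E)$, with parameter $s$, and an affine space.

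Its image contains every point of $D(S_E,\mathfrak b_E)$ with $s=0$. Indeed, if we choose $x_0\ne0$, then all marked columns are nonzero. Generic values of the remaining variables then make all the functions (4.1) nonzero.

Since $t=\theta s^N$, the proposition follows. ∎

## 5. From chain ideals to commuting matrices

Let $V=\bigoplus_{c\in\mathbb Z^2}V_c$ be a bigraded free $\Bbbk$-module of finite rank. Let $\mathbb A_V$ be the affine space of pairs $(\xi,\eta)$ of endomorphisms of degrees $(1,0)$ and $(0,1)$. Let $J_V$ be the ideal generated by the entries of $[\xi,\eta]$.

**Proposition 5.1.** For every chain ideal $I$ there is a module $V$ such that $D(T,I)\prec_1D(\mathbb A_V,J_V)$ and
$$\operatorname{rank}V=(L+1)m^2+m\sum_{j=0}^L(j+1)d_j .$$

*Proof.* Consider the following rectangles in $\mathbb Z^2$:
$$\begin{aligned}
R_{ik}&=\{-k\}\times[1-i,\,i-1]&&(1\le i\le m,\ 1\le k\le L+1),\\
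K_0&=\{0\}\times[1-m,\,0],\\
K_j&=[-j,0]\times[1,m]&&(1\le j\le L).
\end{aligned}$$
Attach the module $\Bbbk$ to each $R_{ik}$, and $\Bbbk^{d_j}$ to $K_j$ for $0\le j\le L$. Let $V_c$ be the direct sum of the modules attached to the rectangles containing $c$. We call the second coordinate of $c$ its height.

Let $\xi_0$ and $\eta_0$ act by the identity along the horizontal and vertical edges inside each rectangle, and by zero otherwise. They commute.

**A family.** Let $\mathbf e_1,\dots,\mathbf e_m$ be the standard basis of $\Bbbk^m$. For $\tau=(A_\bullet,P,\Phi_\bullet)\in T$, define $\mathcal M(\tau)=(\xi,\eta)$ by adding the following components to $(\xi_0,\eta_0)$.

- (a) $\xi:R_{i,k+1}\to R_{ik}$ is $(A_k)_{ii}$ at every height.
- (b) $\xi:R_{i1}\to K_0$ is $P\mathbf e_i$ at heights $1-i,\dots,0$.
- (c) $\eta:K_0\to K_j$ is $\Phi_j$, from $(0,0)$ to $(0,1)$, for $j\ge1$.
- (d) $\xi:R_{i1}\to K_j$ is $\Phi_jP\mathbf e_i$ at heights $1,\dots,i-1$, for $j\ge1$.
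- (e) $\eta:R_{ik}\to K_j$ is $\Phi_jPA_1\cdots A_{k-1}\mathbf e_i$, from $(-k,i-1)$ to $(-k,i)$, for $j\ge k$.

We compare $\eta\xi$ with $\xi\eta$ on each summand.

- On every $K_j$, including $K_0$, they agree.
- On $R_{i1}$, both equal $P\mathbf e_i$ at negative heights and $(\Phi_jP\mathbf e_i)_{j\ge1}$ at the other heights.
- On $R_{i,k+1}$ with $k\ge1$, they agree below the top vertex. At the top vertex, $\eta\xi$ has components $\Phi_jPA_1\cdots A_k\mathbf e_i$ for $j\ge k$, and $\xi\eta$ has the same components for $j\ge k+1$.

So the only nonzero components of $\eta\xi-\xi\eta$ are
$$\Phi_jPA_1\cdots A_j\mathbf e_i:\ R_{i,j+1}\longrightarrow K_j,\quad\text{from }(-j-1,\,i-1)\text{ to }(-j,\,i).\tag{5.1}$$
Their entries are exactly the generators of $I$.

**The deformation complex.** Let $G_V=\prod_cGL(V_c)$. Differentiating the conjugation action and the commutator at $(\xi_0,\eta_0)$ gives a complex
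$$C^0=\operatorname{Lie}G_V\xrightarrow{\ \delta^0\ }C^1=\mathbb A_V\xrightarrow{\ \delta^1\ }C^2=\operatorname{End}(V)_{(1,1)}.$$
It is a direct sum over ordered pairs (source, target) of rectangles. Up to signs, each summand is the tensor product of a horizontal complex, a vertical complex, and the module of homomorphisms between the attached modules.

For a source interval $[a,b]$ and a target interval $[a',b']$, the one-dimensional complex has a basis indexed by $[a,b]\cap[a',b']$ in degree $0$, and by $[a,b]\cap[a'-1,b'-1]$ in degree $1$. Its differential is $(\delta f)_h=f_h-f_{h+1}$, with missing terms read as zero. Therefore:

- if $a'\le a\le b'\le b$, its cohomology is $\Bbbk$ in degree $0$, generated by the sum of the basis vectors;
- if $a<a'\le b+1\le b'$, its cohomology is $\Bbbk$ in degree $1$, generated by any one basis vector;
- otherwise it is acyclic.

In particular, the vertical complex of $(R_{ik},R_{i'k'})$ is acyclic for $i\ne i'$, and the horizontal complex of $(K_0,R_{ik})$ is zero. A source $K_j$ with $j\ge1$ contributes only in degree $0$. By the Künneth formula, the complete list of contributions in positive degree is:

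| pair | horizontal degree | vertical degree | total degree |
|---|---|---|---|
| $(R_{i,k+1},R_{ik})$ | 1 | 0 | 1 |
| $(R_{i1},K_0)$ | 1 | 0 | 1 |
| $(K_0,K_j)$, $j\ge1$ | 0 | 1 | 1 |
| $(R_{i,j+1},K_j)$, $j\ge1$ | 1 | 1 | 2 |

The linear part of $\mathcal M(\tau)$ consists of (a), (b) and (c). We conclude:

1. The derivative of $\mathcal M$ at $0$ identifies $T$ with $H^1(C^\bullet)$.
2. The coordinate vectors of $C^2$ in the positions (5.1) give a basis of $H^2(C^\bullet)$.

**Comparison of the ideals.** Choose a complement $C\subset C^1$ to $\ker\delta^1$, with linear coordinates $u$. Define
$$\Psi:G_V\times T\times C\to\mathbb A_V,\qquad\Psi(g,\tau,u)=g\cdot(\mathcal M(\tau)+u).$$
By (1), its differential at $(1,0,0)$ is surjective. So $\Psi$ is smooth near that section.

The pullback of $J_V$ is generated by the entries of the commutator of $\mathcal M(\tau)+u$. Let $J'\subset\Bbbk[T\times C]$ be the ideal of these entries. Put $I'=I+(u)$ and $\mathfrak n=(\tau,u)$.

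Up to sign, this commutator is the sum of (5.1), $\delta^1u$, and terms with entries in $\mathfrak n\cdot(u)$. Hence $J'\subset I'$. By (2), $C^2$ is the direct sum of $\delta^1(C)\cong C$ and the span of the positions (5.1). Hence $I'=J'+\mathfrak nI'$. By Nakayama's lemma, $J'=I'$ near $V(\mathfrak n)$.

Thus there is an open neighbourhood $\Omega$ of the section $(1,0,0)$ on which $\Psi$ is smooth and pulls $J_V$ back to $I'$.

Finally, consider the smooth map
$$\mathbb G_m\times\Omega\to T\times C,\qquad(\lambda,g,\tau,u)\mapsto(\lambda\tau,\lambda u).$$
It is surjective, because the image of $\Omega$ in $T\times C$ is an open neighbourhood of the zero section. It pulls $I'$ back to $I'$, because $I'$ is homogeneous. Now (D2) and (D3) finish the proof. ∎

## 6. From commuting matrices to Schubert varieties

**Proposition 6.1.** For every bigraded module $V$ there are $v\le u$ in $S_n$, with $n=2\operatorname{rank}V$, such that $D(\mathbb A_V,J_V)\prec_1D(X_u,v)$. The permutations depend only on the ranks $n_c=\operatorname{rank}V_c$.

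*Proof.* Order $\mathbb Z^2$ componentwise and put $\mathbf 1=(1,1)$. Define
$$W_c=V_{c-\mathbf 1}\oplus V_c,\qquad W=\bigoplus_cW_c,\qquad E_i=\bigoplus_{c_1\le i}W_c,\qquad F_j=\bigoplus_{c_2\le j}W_c .$$
Let $\mathcal U\subset GL(W)$ be the unipotent group of all $g$ such that the block $W_a\to W_b$ of $g-1$ vanishes unless $b\ge a+\mathbf 1$.

Let $\Sigma$ be the space of quadruples $(\xi,\eta,\gamma,\kappa)$ with $(\xi,\eta)\in\mathbb A_V$, $\gamma\in G_V$ and $\kappa\in\operatorname{End}(V)_{(1,1)}$. For invertible $t$, put
$$\zeta=-t^{-1}[\xi,\eta]-\gamma\kappa,\qquad\alpha=(\zeta\ \ \gamma):W_c\to V_c,\qquad\beta=\binom1\kappa:V_{c-\mathbf 1}\to W_c .$$
Then $[\xi,\eta]+t\alpha\beta=0$. Since $\xi$ and $\eta$ are nilpotent, we may define
$$g=1+t\,\beta(1-\eta)^{-1}(1-\xi)^{-1}\alpha\ \in\ \mathcal U.$$
The block $W_c\to W_{c+\mathbf 1}$ of $(g-1)/t$ is
$$\begin{pmatrix}\zeta&\gamma\\\kappa\zeta&\kappa\gamma\end{pmatrix}.\tag{6.1}$$
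The blocks $W_c\to W_{c+(2,1)}$ and $W_c\to W_{c+(1,2)}$ have upper right corners $\xi\gamma$ and $\eta\gamma$. In particular, $t$ and $g$ determine the point of $\Sigma$.

Steps 1 and 2 take place over an algebraically closed field. If $\Bbbk=\mathbb Z$, we use $\overline{\mathbb Q}$.

*Step 1: the relative position of $E$ and $gF$.* We claim that, for every $c$,
$$\dim(E_{c_1}\cap gF_{c_2})=\dim W_{\le c}-n_c.\tag{6.2}$$

Consider the complex $V\to V\oplus V\oplus W\to V$ with maps
$$f\mapsto\big((1-\eta)f,\ (1-\xi)f,\ \beta f\big),\qquad(f_1,f_2,z)\mapsto(1-\xi)f_1-(1-\eta)f_2+t\alpha z.$$
Let $\mathcal H$ be its middle cohomology. The expressions
$$z'=z-\beta(1-\xi)^{-1}f_2,\qquad z''=z-\beta(1-\eta)^{-1}f_1$$
vanish on coboundaries. Every class has a unique representative with $f_2=0$, and then $f_1=-t(1-\xi)^{-1}\alpha z$. So $z':\mathcal H\to W$ is an isomorphism, and $z''=gz'$.

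Now consider the subcomplex
$$V_{\le c-\mathbf 1}\to V_{\le c-(1,0)}\oplus V_{\le c-(0,1)}\oplus W_{\le c}\to V_{\le c}.$$
By counting dimensions, its middle cohomology has dimension at least $\dim W_{\le c}-n_c$. This cohomology injects into $\mathcal H$, because $(1-\eta)^{-1}$ preserves the first degree and $(1-\xi)^{-1}$ preserves the second. For the same reason, its classes satisfy $z'\in F_{c_2}$ and $z''\in E_{c_1}$. This proves "$\ge$" in (6.2).

For the reverse inequality, let $W'=\bigoplus_{a_1>c_1,\ a_2\le c_2}W_a$, so that $F_{c_2}=W_{\le c}\oplus W'$. In the matrix of $g:F_{c_2}\to W/E_{c_1}$, select the columns $W'\oplus V_c$, with $V_c\subset W_c$, and the rows $W'\oplus V_c$, with $V_c\subset W_{c+\mathbf 1}$. This submatrix is block triangular. Its diagonal blocks are a unipotent matrix and $t\gamma$. So the rank is at least $\dim W'+n_c$, which proves (6.2).

*Step 2: a dimension count.* The conditions (6.2) define a single orbit of the parabolic group $P_E=\operatorname{Stab}(E)$ on the variety of flags of the type of $F$. Its closure $\mathcal X$ is a Schubert variety.

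The big cell centred at $F$ is a free orbit of the unipotent radical opposite to $\operatorname{Stab}(F)$. Comparing roots shows that multiplication identifies $\mathcal U'\times\mathcal U$ with this radical, where $\mathcal U'$ is its intersection with $P_E$. Hence the intersection of $\mathcal X$ with the big cell is
$$\mathcal U'\times\mathcal N,\qquad\text{where }\ \mathcal N=\{g\in\mathcal U:gF\in\mathcal X\}.\tag{6.3}$$
By Step 1, $\mathcal N$ is nonempty. It is therefore integral, and its codimension in $\mathcal U$ equals the codimension of $\mathcal X$. It contains $1$, since it is stable under a one-parameter diagonal subgroup that contracts $\mathcal U$ to $1$.

If $E$ and a second flag have a common splitting with multiplicities $\mu_c$, the $P_E$-orbit of the second flag has codimension $\sum_{b\ge a+\mathbf 1}\mu_a\mu_b$. This is the codimension in $\mathfrak{gl}(W)$ of the sum of the two parabolic Lie algebras.

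Put $\omega_c=\dim W_c=n_{c-\mathbf 1}+n_c$. By (6.2), our orbit has $\mu_c=\omega_c-\nabla_c$, where
$$\nabla_c=n_c-n_{c-(1,0)}-n_{c-(0,1)}+n_{c-\mathbf 1}.$$
Since $\sum_{a\le c}\nabla_a=n_c=\sum_{b\ge c+\mathbf 1}\nabla_b$, we obtain
$$\begin{aligned}
\dim\mathcal N&=\sum_{b\ge a+\mathbf 1}(\omega_a\omega_b-\mu_a\mu_b)=\sum_cn_c\,(\omega_c+\omega_{c+\mathbf 1}-\nabla_{c+\mathbf 1})\\
&=\sum_cn_c\,\big(n_{c+(1,0)}+n_{c+(0,1)}+n_c+n_{c-\mathbf 1}\big)=\dim\Sigma .
\end{aligned}$$
So the injective map $(g,t):\Sigma\times\mathbb G_m\to\mathcal N\times\mathbb G_m$ is dominant. Over $\mathbb Z$, this dominant map and the decomposition (6.3) are obtained by taking closures of generic fibres.

*Step 3: the deformation space.* By dominance, pullback identifies the coordinate ring of $D(\mathcal N,1)$ with the subring of $\Bbbk[\Sigma][t^{\pm1}]$ generated by $t$ and the entries of $(g-1)/t$.

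These entries are polynomials in $\xi,\eta,\gamma,\kappa,\zeta$. By (6.1) and the sentence following it, they include the entries of $\zeta$, $\gamma$, $\kappa\gamma$, $\xi\gamma$ and $\eta\gamma$. After inverting $\det\gamma$, the ring therefore becomes
$$\Bbbk[t,\xi,\eta,\zeta,\kappa,\gamma^{\pm1}]=\Bbbk\big[t,\xi,\eta,\,t^{-1}[\xi,\eta]\,\big][\kappa,\gamma^{\pm1}].$$
So $D(\mathbb A_V,J_V)\times\operatorname{End}(V)_{(1,1)}\times G_V$ is an open subscheme of $D(\mathcal N,1)$.

Let $X_u$ be the preimage of $\mathcal X$ in the full flag variety, and let $v$ be a coordinate flag refining $F$. By (6.3), the pointed scheme $(X_u,v)$ is locally the product of $(\mathcal N,1)$ and an affine space. Apply (D3). ∎

## 7. Moving the point to the identity

**Proposition 7.1.** Let $v\le u$ in $S_n$, let $w_0\in S_n$ be the longest element, and let $w\in S_{3n}$ have permutation matrix
$$\begin{pmatrix}0&0&u^{-1}\\0&w_0&0\\v&0&0\end{pmatrix}.$$
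Then $D(X_u,v)\prec_1D(X_w,\mathrm{id})$.

*Proof.* For a permutation $\pi$, write $\widetilde X_\pi$ for the closure of $B\pi B$ in the general linear group. Divide $g\in GL_{3n}$ into $n\times n$ blocks.

On the open set where $g_{31}$ and $(g^{-1})_{31}$ are invertible, block Gaussian elimination writes $g$ uniquely as $h\,a\,h'$. Here $h$ and $h'$ are block upper unitriangular, and $a$ is block antidiagonal. Moreover $g_{31}=a_{31}$ and $(g^{-1})_{31}=a_{13}^{-1}$. On this open set, $\widetilde X_w$ is therefore defined by
$$g_{31}\in\widetilde X_v,\qquad(g^{-1})_{31}\in\widetilde X_u.\tag{7.1}$$

The lower unitriangular matrices form a chart of $GL_{3n}/B$ at $\mathrm{id}$. In the coordinates of (D4), write
$$g=\begin{pmatrix}L_1&0&0\\tH&L_2&0\\tC&tK&L_3\end{pmatrix},\qquad L_i=1+tL_i',$$
with $L_i'$ strictly lower triangular. Then
$$-t^{-1}(g^{-1})_{31}=L_3^{-1}\big(C-tKL_2^{-1}H\big)L_1^{-1}=C+t\Delta,$$
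where $\Delta$ is the sum of $-L_3^{-1}KL_2^{-1}HL_1^{-1}$ and a polynomial matrix not involving $K$. Where $H$ is invertible, we may thus use $\Delta$ as a coordinate in place of $K$.

Restrict to the open set where $H$, $C$ and $C+t\Delta$ are invertible and $C\notin\widetilde X_v\setminus BvB$. By (7.1) and (D4), the part of $D(X_w,\mathrm{id})$ in this set is the closure of
$$\{t\ne0,\ \ C\in BvB,\ \ C+t\Delta\in\widetilde X_u\}.$$
The Bruhat decomposition gives morphisms $b,b':BvB\to B$ with $C=bvb'$. Substitute $\Delta=b\Delta'b'$. The last condition becomes $v+t\Delta'\in\widetilde X_u$.

So this open part of $D(X_w,\mathrm{id})$ is the product of $D(\widetilde X_u,v)$ and the smooth scheme with coordinates $(L_1',L_2',L_3',H,C)$. Finally, near $v$, the scheme $\widetilde X_u$ is the product of a neighbourhood of $v$ in $X_u$ with $B$. Apply (D2) and (D3). ∎

## 8. Proofs of the main results

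### Proof of Theorem C

Combine Propositions 3.1, 4.1, 5.1, 6.1 and 7.1, using (D1). None of the combinatorial data depends on $\Bbbk$. The resulting permutation lies in $S_n$ with
$$n=6\operatorname{rank}V=O\big((q+N)^3\big).\tag{8.1}$$
∎

### Proof of Corollary D

In any $D(S,I)$, the open set where some $f/t$ with $f\in I$ is invertible is a $\mathbb G_m$-torsor over the blow-up of $I$. The correspondence of Theorem C maps into this open subset of $D(X_w,\mathrm{id})$, because $H$ is invertible in the proof of Proposition 7.1.

So every point of the exceptional divisor of the blow-up of $\mathfrak a$ is smoothly equivalent to a point of the blow-up of $X_w$ along $\mathrm{id}$. Points off the exceptional divisor are smooth. ∎

### Proof of Theorem B

Apply Theorem C to $\mathfrak a=(x^4,x^3y,xy^3,y^4)$. The coordinate ring $G=\operatorname{gr}_{\mathfrak a}\Bbbk[x,y]$ of its normal cone has dimension two. We have
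$$x^2y^2\notin\mathfrak a,\qquad(x,y)\,x^2y^2\subset\mathfrak a,\qquad\mathfrak a\,x^2y^2\subset\mathfrak a^2 .$$
So the class of $x^2y^2$ is nonzero and is killed by the homogeneous maximal ideal of $G$. That ideal is therefore an embedded prime.

The classes of $x$ and $y$ are nilpotent, and
$$G_{\rm red}=G/(x,y)\cong\Bbbk[x^4,x^3y,xy^3,y^4].$$
This is Macaulay's well-known example of a domain that is not Cohen–Macaulay.

Let $U$ be the correspondence of Theorem C. The subscheme $\{s=0\}\subset U$ is smooth and surjective over $\operatorname{Spec}G$. The subscheme $\{s^N=0\}=\{t=0\}$ is smooth over the tangent cone of $X_w$.

Since $s$ is a nonzerodivisor, these two subschemes have the same associated points and the same reduction. Since $N\ge2$, the second is non-reduced at each of its points.

Smooth morphisms commute with reduction. At corresponding points, they preserve and reflect reducedness, the Cohen–Macaulay property, and the absence of embedded primes. All three assertions follow. ∎

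A scheme with a reduced Gröbner degeneration is reduced. So Theorem B also disproves the degeneration conjectures of [LY2].

### Proof of Theorem A

Apply Theorem C over $\mathbb Z$, with $r=0$ and $\mathfrak a=(M)$. By Proposition 3.1 and (8.1), $n=O((\log M)^3)$.

Let $O$ be the coordinate ring over $\mathbb Z$ of the standard affine chart of $X_w$ at $\mathrm{id}$. Let $\mathfrak m$ be the ideal of the section $\mathrm{id}$, and put $d=\ell(w)$. The ring $O$ is a domain, flat over $\mathbb Z$.

We use the standard fact that the geometric fibres of a Schubert scheme over $\mathbb Z$ are the reduced Schubert varieties [J, Part II, Chapter 14]. It gives
$$\dim_{\mathbb F_p}(O/\mathfrak m^k)\otimes\mathbb F_p-\dim_{\mathbb Q}(O/\mathfrak m^k)\otimes\mathbb Q=\big(\operatorname{mult}_p(w)-\operatorname{mult}_0(w)\big)\frac{k^d}{d!}+o(k^d).\tag{8.2}$$
Since $O/\mathfrak m^k$ is a finitely generated abelian group, the left side is the dimension of
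$$\operatorname{Tor}_1^{\mathbb Z}(O/\mathfrak m^k,\mathbb F_p)=(\mathfrak m^k\cap pO)/p\mathfrak m^k.\tag{8.3}$$

Let $p\mid M$. The normal cone of $\mathfrak a$ is $\operatorname{Spec}(\mathbb Z/M)[z]$, which has a generic point of residue characteristic $p$. Hence so does $\{s=0\}\subset U$. Smooth morphisms send generic points to generic points. So the divisor $\{t=0\}$ of $D(X_w,\mathrm{id})$ has a generic point of residue characteristic $p$.

Let $\mathfrak q$ be the corresponding prime of the graded domain
$$\mathcal R=O[t,\mathfrak m/t]=\bigoplus_{k\in\mathbb Z}\mathfrak m^kt^{-k},$$
where $\mathfrak m^k=O$ for $k\le0$. This prime is minimal over $(t)$, so it is homogeneous of height one. It contains $p$, so it is also minimal over $(p)$.

The generic fibre of $\operatorname{Spec}\mathcal R\to\operatorname{Spec}\mathbb Z$ has dimension $d+1$, and every component of a fibre has at least that dimension. Thus $\mathcal R/\mathfrak q$ is an $\mathbb F_p$-algebra, generated in degree one, of dimension at least $d+1$.

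As $\mathfrak q$ is an associated prime of $\mathcal R/p\mathcal R$, it is the annihilator of a homogeneous element $f\in\mathcal R/p\mathcal R$, say of degree $k_0$. Every multiple of $f$ is killed by $t$. An element of $(\mathcal R/p\mathcal R)_k=\mathfrak m^k/p\mathfrak m^k$ that is killed by $t$ is represented by an element of $p\mathfrak m^{k-1}$, so it belongs to (8.3).

For $k\ge k_0$, the dimension of (8.3) is therefore at least
$$\dim(\mathcal R/\mathfrak q)_{k-k_0}\ \ge\ \binom{k-k_0+d}{d}.$$
Comparing with (8.2) gives $\operatorname{mult}_p(w)\ge\operatorname{mult}_0(w)+1$. ∎

### Remarks

The same varieties are Schubert varieties for every group with a Levi subgroup of type $A_{n-1}$. So the results also hold in types B, C and D in large rank.

The permutations constructed here are large, and we have not tried to minimize them. We do not decide the weaker conjecture of [LY1] that the $h$-polynomial of the tangent cone has nonnegative coefficients. A positive combinatorial rule for multiplicities over $\mathbb C$ may still exist, but by Theorem A it must fail in every positive characteristic.

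## References

[AIJK] D. Anderson, T. Ikeda, M. Jeon, R. Kawago, *The multiplicity of a singularity in a vexillary Schubert variety*, arXiv:2112.07375.

[BF] K. Behrend, B. Fantechi, *The intrinsic normal cone*, Invent. Math. 128 (1997), 45–88.

[GK] W. Graham, V. Kreiman, *Cominuscule points and Schubert varieties*, arXiv:1701.05956.

[J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.

[Ku] S. Kumar, *The nil Hecke ring and singularity of Schubert varieties*, Invent. Math. 123 (1996), 471–506.

[LS] V. Lakshmibai, C. S. Seshadri, *Singular locus of a Schubert variety*, Bull. Amer. Math. Soc. 11 (1984), 363–366.

[LV] S. H. Lee, R. Vakil, *Mnëv–Sturmfels universality for schemes*, in *A Celebration of Algebraic Geometry*, Clay Math. Proc. 18 (2013).

[LW] V. Lakshmibai, J. Weyman, *Multiplicities of points on a Schubert variety in a minuscule $G/P$*, Adv. Math. 84 (1990), 179–208.

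[LY1] L. Li, A. Yong, *Kazhdan–Lusztig polynomials and drift configurations*, Algebra Number Theory 5 (2011), 595–626.

[LY2] L. Li, A. Yong, *Some degenerations of Kazhdan–Lusztig ideals and multiplicities of Schubert varieties*, Adv. Math. 229 (2012), 633–667; arXiv:1001.3437.

[Ma] A. Maffei, *Quiver varieties of type A*, arXiv:math/9812142.

[MV] I. Mirković, M. Vybornov, *Quiver varieties and Beilinson–Drinfeld Grassmannians of type A*, arXiv:0712.4160.

[V] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006), 569–590.

[WY] A. Woo, A. Yong, *Schubert geometry and combinatorics*, arXiv:2303.01436.
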